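\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\g{\mathfrak g}
\def\ad{\mathop{\rm ad}\nolimits}
\def\Pf{\mathop{\rm Pf}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\cD{{\cal D}}
\def\cL{{\cal L}}
\def\cI{{\cal I}}
\def\cB{{\cal B}}
\def\cF{{\cal F}}
\def\cR{{\cal R}}
\def\br#1{\langle #1\rangle}
\begin{document}

\centerline{CONFIGURATIONS OF ANY NUMBER OF D-INSTANTONS.}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{ABSTRACT}
\vskip 0.3cm

The zero-dimensional reduction of super Yang--Mills theory in four, six or ten
dimensions is integrated exactly for every compact semisimple gauge group, with
no contour prescription. In ten dimensions the answer is a finite sum over pairs
of commuting $su(2)$ embeddings. For $N$ D-instantons this proves that the
partition function is $\sum_{a|N}a^{-2}$. The measure for two widely separated
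clusters of arbitrary charges is obtained with its exact normalization, and
establishes the conjectured power-law tail of the eigenvalue distribution.
\vskip 1cm

Type IIB string amplitudes in flat space receive non-perturbative corrections
from D-instantons. The collective coordinates of $N$ of them are the matrices of
ten-dimensional $U(N)$ super Yang--Mills theory reduced to a point
\cite{witten}, so the weight of the charge $N$ sector is a finite-dimensional
integral. The same integral defines the IKKT model \cite{ikkt} and gives the
bulk term in the D-particle index. It is difficult to control because of its
flat directions, along which the instantons separate into clusters.

Green and Gutperle \cite{gg1} integrated out the off-diagonal variables for
$N=2$ and found the potential between two instantons in closed form. They
remarked that their treatment of the fermions would be hard to extend to larger
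$N$. The complete $N=2$ integral was evaluated in \cite{yi,ss}, and the value
$\sum_{a|N}a^{-2}$ for general $N$ was conjectured in \cite{gg2}. Moore,
Nekrasov and Shatashvili \cite{mns} arrived at this value by deforming the model
into an eigenvalue integral. That integral diverges and, as they explain, its
poles were selected so as to give the expected answer.

Their prescription agrees with Monte Carlo estimates at low rank \cite{kns} and
has been applied to other gauge groups. The ten-dimensional model was treated
for groups of low rank in \cite{staudacher,fischbacher}. The four-dimensional
model was treated by Pestun \cite{pestun} and, for all simple groups, by Eager
\cite{eager}, who organized the residues by distinguished nilpotent orbits.
Pestun lists as open problems both the justification of the method and the
evaluation of the six- and ten-dimensional integrals for a general group. What
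has been proved for general groups is convergence \cite{aw}. Mass terms that
preserve all the supersymmetries allow a controlled localization, but the
partition function then diverges when the mass is removed
\cite{hl,kmpvz,martina} (see also \cite{austing}), and a conjectural
prescription is again needed \cite{kmpvz}.

In this paper we evaluate the convergent euclidean integrals themselves, for all
groups. We use a deformation that gives mass to every boson but leaves two
spinor components massless. These two components suppress separated clusters
strongly enough for the massless limit to be continuous. The estimate that shows
this also determines the long-distance measure for two clusters of any charges.

Let $G$ be a compact group whose Lie algebra $\g$ is semisimple, with dimension
$n$ and rank $r$. An invariant inner product $(\ ,\ )$, extended bilinearly to
complex fields, fixes the measures on $\g$ and $G$. For $N$ D-instantons with
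the centre of mass removed, $G=SU(N)/Z_N$. Let $d=4,6$ or $10$ and $q=d-2$. The
bosons $A_\mu\in\g$ will be divided into $X_1,\dots,X_q$ and
$\sigma_1,\sigma_2$, with $\phi=\sigma_1+i\sigma_2$ and
$\bar\phi=\sigma_1-i\sigma_2$. The $2q$ fermions are $\Psi_a$ ($a=1,\dots,q$) and
$\chi_p$ ($p=0,\dots,q-1$).

It will be useful to have explicit gamma matrices. Let $e_{ab}$ be the
antisymmetric matrix with entries $+1$ at $(a,b)$ and $-1$ at $(b,a)$. Set
$J_0=1$ and take the anticommuting complex structures of \cite{cdfn} in the form
\begin{equation}\label{jdef}
\begin{aligned}
J_1&=e_{12}+e_{34}+e_{58}+e_{67},\quad & J_2&=e_{13}+e_{42}+e_{56}+e_{78},\\
J_3&=e_{14}+e_{23}+e_{68}+e_{75}, & J_4&=e_{15}+e_{82}+e_{63}+e_{47},\\
J_5&=e_{16}+e_{72}+e_{35}+e_{84}, & J_6&=e_{17}+e_{26}+e_{83}+e_{54},\\
J_7&=e_{18}+e_{25}+e_{37}+e_{46}.
\end{aligned}
\end{equation}
For $q<8$, here and below, anything with an index out of range is deleted. Put
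$(\gamma_a)_{pb}=(J_p)_{ab}$, so that $\gamma_1=1$ and
$\gamma_a^T\gamma_b+\gamma_b^T\gamma_a=2\delta_{ab}$, and let
$\Delta=\sum_a\gamma_a\otimes\ad X_a$. The bosonic action and the fermion matrix
are
\begin{equation}
V_0=\frac12\sum_{\mu<\nu}|[A_\mu,A_\nu]|^2,\qquad
\cD_0=\begin{pmatrix}\ad\bar\phi&-i\Delta^T\\ i\Delta&\ad\phi\end{pmatrix}
=\Gamma^\mu\otimes\ad A_\mu .
\end{equation}
The $\Gamma^\mu$ are euclidean Weyl matrices. The one that multiplies $\sigma_1$
is the identity and the others are $i\hat\Gamma^j$, where the $d-1$ matrices
$\hat\Gamma^j$ are real, symmetric and anticommuting. The coupling constant can
be scaled away, and the partition function in the usual normalization
\cite{kns,staudacher} is
\begin{equation}\label{zdef}
Z_d(G)=\frac1{(2\pi)^{(d-1)n/2}\vol G}\int dA\;\Pf\cD_0\;e^{-V_0}.
\end{equation}
The sign of the Grassmann measure is fixed by
$\Pf\left(\begin{smallmatrix}0&-B^T\\ B&0\end{smallmatrix}\right)=\det B$.

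We will show that
\begin{equation}\label{z46}
Z_4(G)=Z_6(G)=\sum_{\rho:\,su(2)\to\g}\frac1{|G_\rho|}
\prod_{j}\left(\frac j{j+1}\right)^2
\end{equation}
and that, for every $t>0$,
\begin{equation}\label{z10}
Z_{10}(G)=\sum_{\rho:\,su(2)\oplus su(2)\to\g}\frac1{|G_\rho|}\prod_{(j,j')}
\frac{[\,j^2+tj'^2\,]\,[\,(j+1)^2+t(j'+1)^2\,]}
{[\,j^2+t(j'+1)^2\,]\,[\,(j+1)^2+tj'^2\,]} .
\end{equation}
The sums run over the $G$-conjugacy classes of homomorphisms $\rho$, not
necessarily injective, whose centralizer $G_\rho$ is finite. The products run
over the spins of the irreducible summands of $\g_{\mathbb C}$, with
multiplicity. The classes in (\ref{z46}) correspond to the distinguished
nilpotent orbits. For $d=4$ an answer of this form is therefore due to
\cite{eager}, and our contribution is the proof that it equals (\ref{zdef}). We
know of no earlier statement of (\ref{z10}).

We will also obtain the measure for the relative super-coordinates $(x,\theta)$
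of two clusters of charges $N_1$ and $N_2=N-N_1$, which is defined precisely
below. Take $x$ along the $\sigma_1$ axis. As $L=|x|\to\infty$ with
$\theta/L^{3/2}$ fixed,
\begin{equation}\label{cluster}
{\cal Z}_{N_1N_2}(x,\theta)\to
\frac{Z_d(N_1)Z_d(N_2)}{(2\pi)^{(d+1)/2}}
\left(\frac N{2N_1N_2}\right)^{(d-3)/2}\det(1+S^2)^{-N_1N_2/2},
\end{equation}
where $S_{jk}=\theta\hat\Gamma^j\hat\Gamma^k\theta/L^3$,
$Z_d(N)=Z_d(SU(N)/Z_N)$ and $Z_d(1)=1$.

We begin with a bound on the flat directions that is uniform in the masses.
Write $\br x=(1+|x|^2)^{1/2}$. Let $b_\mu$ ($\mu=1,\dots,d$) and $f_u$
($u=1,\dots,2q$) lie in $[0,1]$, and put $U=V_0+\sum b_\mu^2|A_\mu|^2$. Let
${\cal M}$ be an antisymmetric matrix acting on the spinor index, with
$|{\cal M}_{uv}|\le C_0\sqrt{f_uf_v}$ in some unitary basis. Then, for any $c>0$
and $\tau\ge0$,
\begin{equation}\label{bound}
\int dA\,\br A^\tau\,|\Pf(\cD_0+{\cal M})|\,e^{-cU}\le C\,\cI_\tau\,\cI_0^{\,r-1},
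\end{equation}
where $C$ is independent of $b$ and $f$, and
\begin{equation}
\cI_\tau=\int d^dx\;\br x^\tau\,\br{bx}^{-d}\prod_{u=1}^{2q}
\left(f_u+\br x^{-3}\right)^{1/2},\qquad (bx)_\mu=b_\mu x_\mu .
\end{equation}
With no masses $\cI_\tau$ is finite for $\tau<2d-6$, which is the theorem of
Austing and Wheater \cite{aw}. The proof of (\ref{bound}) starts from the
splitting of $\g$ used there, and turns the one-loop branched polymer counting
of \cite{aikkt} into an inequality.

The first step is that any configuration with $V_0\le1$ lies within a bounded
distance of a commuting one. We use induction on $n$ and may assume $|A|\ge1$.
Conjugate the largest $A_\mu$ into the positive Weyl chamber. Some simple root
is then of order $|A|$ on it. Let $\mathfrak l$ be the Levi subalgebra obtained
by deleting this root. On $\mathfrak l^\perp$ the inverse of $\ad A_\mu$ is
$O(1/|A|)$, so the components of all the $A_\nu$ in $\mathfrak l^\perp$ are
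$O(1/|A|)$. Their components in $\mathfrak l$ therefore have bounded
commutators, and after a rescaling the induction hypothesis applies to
$[\mathfrak l,\mathfrak l]$.

Now restrict to the region $U\le\Lambda^4$, where $\Lambda$ is a positive
integer. The symbol $\lesssim$ will denote an inequality up to a constant times
a fixed power of $\Lambda$. Such powers are harmless, because the regions are
summed with weights $e^{-c(\Lambda-1)^4}$. By scaling, there is a commuting
configuration $A^0$ with $|A-A^0|\lesssim1$. It lies in a Cartan subalgebra, and
each root $\alpha$ gives a vector $\alpha(A^0)\in{\mathbb R}^d$. By compactness
of a product of spheres, there is a fixed finite set of unit vectors, one of
which, $e$, obeys $|\alpha(A^0)|\le C|e\cdot\alpha(A^0)|$ for all roots at once.
For this $e$,
\begin{equation}\label{generic}
|[A_\mu,\xi]|\lesssim|[e\cdot A,\xi]|+|\xi|\qquad
\hbox{for all }\xi\in\g_{\mathbb C}.
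\end{equation}
Conjugate $e\cdot A$ into a fixed Cartan subalgebra $\mathfrak t$. Write
$A=A^{\mathfrak t}+\omega$ with $\omega\perp\mathfrak t$ and $e\cdot\omega=0$,
and put $\ell_\alpha=\br{\alpha(A^{\mathfrak t})}$. Taking $\xi$ in
(\ref{generic}) to be a root vector gives
$\ell_\alpha\lesssim\br{\alpha(e\cdot A)}$, and taking $\xi\in\mathfrak t$ gives
$|\omega|\lesssim1$. Since also $|[e\cdot A,A_\mu]|\lesssim1$, the root
components obey
\begin{equation}\label{omega}
|\omega^\alpha|\lesssim1/\ell_\alpha .
\end{equation}
The Weyl jacobian is at most $C\prod_{\alpha>0}\ell_\alpha^2$. Together with the
volume allowed by (\ref{omega}), it gives a factor
$\lesssim\prod_{\alpha>0}\ell_\alpha^{-2q}$.

To bound the Pfaffian, choose roots $\beta_1,\dots,\beta_r$ in succession, each
with the smallest $\ell_\alpha$ among the roots outside the span of its
predecessors. Put $\ell_k=\ell_{\beta_k}$ and let $h_1,\dots,h_r$ be the
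Gram--Schmidt basis of $\mathfrak t$ obtained from the $\beta_k$. Then
$\alpha(h_k)\ne0$ implies $\ell_\alpha\ge\ell_k$. Assign the scale
$\ell_\alpha^{1/2}$ to each of the $4q$ fermions that belong to $\pm\alpha$, and
the scale $(f_u+\ell_k^{-3})^{1/2}$ to the fermion with spinor index $u$ along
$h_k$.

Every entry of $\cD_0+{\cal M}$ is $\lesssim$ the product of the scales of its
row and column. Indeed, between root fermions $A^{\mathfrak t}$ contributes
$O(\ell_\alpha)$ to the diagonal blocks, and all other terms are $\lesssim1$.
Between Cartan fermions there is only ${\cal M}_{uv}\delta_{kk'}$. A mixed entry
is proportional to $\alpha(h_k)\omega^\alpha$, so it either vanishes or is
$\lesssim\ell_\alpha^{-1}\le\ell_\alpha^{1/2}\ell_k^{-3/2}$. Hence
\begin{equation}\label{pfbound}
|\Pf(\cD_0+{\cal M})|\lesssim\prod_{\alpha>0}\ell_\alpha^{2q}\;
\prod_{k=1}^r\prod_{u=1}^{2q}\left(f_u+\ell_k^{-3}\right)^{1/2}.
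\end{equation}
The first product cancels the bosonic factor. The remaining integration
variables are $x_k=(h_k,A^{\mathfrak t})\in{\mathbb R}^d$, and they satisfy
$\br{x_k}\lesssim\ell_k$, $|bx_k|\lesssim1$ and $\br A\lesssim\max_k\br{x_k}$.
Summing over the finitely many choices of $e$ and $\beta_k$ proves
(\ref{bound}).

The same decomposition controls cubic terms, whose effect on convergence was
studied in \cite{aw2}. In $(A_\mu,[A_\nu,A_\lambda])$ the terms with two or
three Cartan factors vanish. The rest are bounded when $V_0\le1$, by
(\ref{omega}). Scaling then gives
\begin{equation}\label{cubic}
|(A_\mu,[A_\nu,A_\lambda])|\le CV_0^{3/4}.
\end{equation}

We will now deform the models with $d=6$ and $d=10$. For $p\ge1$ define
$F_p=\frac12(J_p)_{ab}[X_a,X_b]$. The Jacobi identity gives
\begin{equation}\label{squares}
\sum_p|F_p|^2=\sum_{a<b}|[X_a,X_b]|^2 .
\end{equation}
One checks from (\ref{jdef}) that the tensor $(J_p)_{ab}$ is invariant under two
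commuting rotations,
\begin{equation}\label{kdef}
\begin{aligned}
K_1&=e_{12}-e_{34},\quad & K_2&=e_{56}-e_{78}\quad&&\hbox{on the indices }a,b,\\
K_1&=e_{47}+e_{56}, & K_2&=e_{45}-e_{67}&&\hbox{on the index }p .
\end{aligned}
\end{equation}
For $E_1,E_2>0$ put $\cL_s=\ad\sigma_s-E_sK_s$ ($s=1,2$), $\cL=\cL_1+i\cL_2$ and
$\bar\cL=\cL_1-i\cL_2$. With auxiliary bosons $H_p$ ($p\ge1$), the equivariant
supercharge of \cite{mns} acts as
\begin{equation}
\begin{gathered}
QX=\Psi,\qquad Q\Psi=\cL X,\qquad Q\chi_p=H_p,\qquad QH_p=(\cL\chi)_p,\\
Q\sigma_1=-i\chi_0,\qquad Q\sigma_2=\chi_0,\qquad Q\chi_0=[\sigma_1,\sigma_2].
\end{gathered}
\end{equation}
It preserves the measure, and satisfies $Q\phi=0$ and $Q^2=\cL$. We take the
action to be $QW/\hbar$, where
\begin{equation}\label{wdef}
W=\tfrac12(\Psi,\bar\cL X)+\tfrac12(\chi_0,[\sigma_1,\sigma_2])
+\sum_{p\ge1}\left(\chi_p,\;\tfrac12H_p+iF_p-i\zeta_p\right).
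\end{equation}
Here $\zeta_1=m\sigma_1$ and $\zeta_2=m\sigma_2$ with $m>0$, and the other
$\zeta_p$ vanish. A linear term in one of the equations also appears in
\cite{mns}. The special rotations (\ref{kdef}) fix $\chi_1$, $\chi_2$ and
$\chi_3$, which allows us to use two such terms and keep $\chi_3$ massless.
Since $W$ is invariant under $G$ and the $K_s$, we have $Q^2W=0$.

Integrating over $H$ and the fermions gives, with a fixed normalization,
\begin{equation}\label{zdeformed}
Z(\hbar,E_s,m)=\frac1{(2\pi\hbar)^{(d-1)n/2}\vol G}\int dA\;\Pf\cD\;e^{-V/\hbar},
\end{equation}
where
\begin{equation}\label{vdef}
V=\frac12|[\sigma_1,\sigma_2]|^2+\frac12\sum_s|\cL_sX|^2
+\frac12\sum_p|F_p-\zeta_p|^2
\end{equation}
and
\begin{equation}
\cD=\begin{pmatrix}\bar\cL&-i\Delta^T\\ i\Delta&\cL\end{pmatrix}+{\cal M}_m .
\end{equation}
The last term is the matrix of the bilinear $m(\chi_0,\chi_1+i\chi_2)$.

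By (\ref{squares}), $V$ is the sum of $V_0$, cubic terms of the type
(\ref{cubic}), and mass terms. The masses are $E_1$ for $X_1,\dots,X_4$, $E_2$
for $X_5,\dots,X_8$, and $m$ for the $\sigma_s$. Using these as the $b_\mu$ in
$U$, (\ref{cubic}) implies
\begin{equation}\label{coercive}
V\ge\tfrac12U-C\max(E_1,E_2,m)^4 .
\end{equation}
The integrand thus has gaussian decay once $H$ has been integrated out. The
derivatives of $e^{-QW/\hbar}$ with respect to $\hbar$ and $m$ are $Q$-exact, so
they integrate to zero with no boundary term. Rescaling $A$ also shows that
$Z(\hbar,E_s,m)=Z(\epsilon^4\hbar,\epsilon E_s,\epsilon m)$. It follows that
(\ref{zdeformed}) can depend only on $t=E_2^2/E_1^2$.

To identify it with $Z_d(G)$, set $\hbar=1$, $E_1=\epsilon$,
$E_2=\epsilon\sqrt t$ and $m=\epsilon^2$, and let $\epsilon\to0$. By
(\ref{coercive}) we may apply (\ref{bound}) with $b_\mu=\epsilon$ for the $X_a$
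and $b_\mu=0$ for the $\sigma_s$. We may take $f_u=\epsilon$ for the $2q-4$
fermions $\Psi_a,\chi_4,\dots,\chi_7$, $f_u=\epsilon^2$ for $\chi_0$ and
$\chi_1+i\chi_2$, and $f_u=0$ for $\chi_3$ and $\chi_1-i\chi_2$. Write
$x=(y,z)\in{\mathbb R}^q\times{\mathbb R}^2$. Since
$\epsilon+\br x^{-3}\le2\br{\epsilon y}/\br y$,
\begin{equation}\label{uniform}
\begin{aligned}
\cI_{1/2}&\le C\int d^qy\,d^2z\;
\frac{\epsilon^2\br x^{-5/2}+\br x^{-11/2}}{\br y^{q-2}\br{\epsilon y}^4}\\
&\le C'\int d^qy\left(\frac{\epsilon^2\br y^{3/2-q}}{\br{\epsilon y}^4}
+\br y^{-3/2-q}\right)\le C''(\epsilon^{1/2}+1).
\end{aligned}
\end{equation}
The region $|A|>R$ therefore contributes $O(R^{-1/2})$, uniformly in $\epsilon$.
On $|A|\le R$ the integrand converges uniformly to that of (\ref{zdef}). Hence
\begin{equation}\label{equal}
Z(\hbar,E_s,m)=Z_d(G)\qquad\hbox{for all }\hbar,E_1,E_2,m>0 .
\end{equation}
The two massless fermions supplied a factor $\br x^{-3}$ in (\ref{uniform}). If
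every field had a mass of order $\epsilon$, then $\cI_0$ would grow as
$\epsilon^{-2}$, which matches the divergence found in \cite{hl,kmpvz,martina}.

We can now take $\hbar\to0$, for which we need the zeros of $V$. Suppose that
$\cL_1X=\cL_2X=0$. Then $\sigma_1$ commutes with $X_5,\dots,X_8$, and
$-2(\sigma_1,[X_3,X_4])=E_1(|X_3|^2+|X_4|^2)$. The corresponding statements hold
for $\sigma_2$. Expanding the squares with the help of (\ref{squares}) gives
\begin{equation}\label{onshell}
\begin{aligned}
\sum_p|F_p-\zeta_p|^2={}&|[X_1,X_2]-m\sigma_1|^2+|[X_5,X_6]-m\sigma_2|^2
+{\sum_{a<b}}'|[X_a,X_b]|^2\\
&+mE_1(|X_3|^2+|X_4|^2)+mE_2(|X_7|^2+|X_8|^2),
\end{aligned}
\end{equation}
where the prime omits the pairs $12$ and $56$. Thus $V=0$ precisely when
$X_3=X_4=X_7=X_8=0$ and
\begin{equation}\label{vacua}
\begin{aligned}
(X_1,X_2,\sigma_1)&=(\sqrt{mE_1}\,T_1,\ \sqrt{mE_1}\,T_2,\ E_1T_3),\\
(X_5,X_6,\sigma_2)&=(\sqrt{mE_2}\,T'_1,\ \sqrt{mE_2}\,T'_2,\ E_2T'_3),
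\end{aligned}
\end{equation}
where $T$ and $T'$ are mutually commuting triples that obey $[T_1,T_2]=T_3$ and
its cyclic permutations. These are the homomorphisms $\rho$. For $d=6$ we have
$T'=0$.

The Hessian $V''$ at such a point vanishes only along the gauge orbit. To see
this, let $\cB$ be the space in which $X$ and $\Psi$ take values, and $\cF$ that
of $\chi$. At (\ref{vacua}) the $\cL_s$ are commuting antisymmetric operators on
$\g$, $\cB$ and $\cF$. We denote their common kernels by a subscript $0$. A null
vector of $V''$ solves the linearization of each equation whose square appears
in (\ref{vdef}). The equation
$[\delta\sigma_1,\sigma_2]+[\sigma_1,\delta\sigma_2]=0$ shows that the
$\delta\sigma_s$ lie in $\g_0$ after a gauge variation is subtracted. In
\begin{equation}
\cL_s\,\delta X+[\delta\sigma_s,X]=0
\end{equation}
the second term then lies in $\cB_0$ and the first is orthogonal to $\cB_0$, so
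both vanish. Since $\delta\sigma_s$ commutes with $X$, it is orthogonal to
$\delta F_s$, and $\delta F_s=m\,\delta\sigma_s$ forces $\delta\sigma_s=0$.

The identity (\ref{onshell}) now holds along the whole line
$X+\epsilon\,\delta X$, where its left side is $O(\epsilon^4)$. Therefore
$\delta X_a=0$ for $a=3,4,7,8$, and the other components preserve the
commutation relations of $\rho$ to first order. By Whitehead's lemma, the first
cohomology of a semisimple Lie algebra in a finite-dimensional module vanishes,
so such a variation is a gauge variation. The orbits are thus isolated, and by
(\ref{coercive}) they are finite in number.

Laplace's method now applies. The orbit of $\rho$ has codimension
$(d-1)n+\dim G_\rho$, so it contributes $O(\hbar^{\dim G_\rho/2})$ to
(\ref{zdeformed}). Only finite centralizers survive, and
\begin{equation}\label{laplace}
Z_d(G)=\sum_\rho\frac1{|G_\rho|}\,\frac{{\cal J}\,\Pf\cD}{\sqrt{\det'V''}} .
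\end{equation}
Here ${\cal J}$ is the volume jacobian of $\xi\mapsto[\xi,A]$, and $\det'$ is
taken normal to the orbit. This holds for every $m$, so we may evaluate each
term as $m\to0$ with the $E_s$ fixed. In that limit $\cL$ is of order one,
$\Delta$ is of order $\sqrt m$, and the terms arising from $\zeta_p$ are of
order $m$. All the determinants split into the common kernel of the $\cL_s$ and
its orthogonal complement.

Consider the kernel first. The restriction $\Delta_0:\cB_0\to\cF_0$ is
injective. Indeed, its components with $p\ge1$ are the $\delta F_p$, so a vector
that it annihilates is a null vector of $V''$ and has the form $[\xi,X]$. The
$p=0$ component says that this vector is orthogonal to all those of that form.
The two spaces also have the same dimension. There is no multiplet $(0,0)$ in
$\g_{\mathbb C}$, because $G_\rho$ is finite. By (\ref{kdef}), any other
multiplet $(j,j')$ contributes eight to each dimension if both spins are
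positive integers, four to each if one is a positive integer and the other is
zero, and nothing otherwise. So $\Delta_0$ is invertible.

Let $\cR:\g_0\to\cB_0$ be the injective map $\xi\mapsto[\xi,X]$. The $p=0$
component of $\Delta_0$ is $\cR^T$. To leading order the Hessian in the kernel
is $\sum_s|\cR\,\delta\sigma_s|^2+\sum_p|\delta F_p|^2$. The factors coming from
${\cal J}$, from the $\delta\sigma_s$ and from $\delta X$ are, in that order,
\begin{equation}\label{kernel}
\det(\cR^T\cR)^{1/2}\times\frac1{\det(\cR^T\cR)}\times
\frac{\det(\cR^T\cR)^{1/2}}{|\det\Delta_0|}=\frac1{|\det\Delta_0|}.
\end{equation}
On the complement we can set $m=0$. There ${\cal J}$ cancels the determinant
coming from $|[\sigma_1,\sigma_2]|^2$, since each supplies the modulus of every
non-zero eigenvalue of $\ad\phi$ once. The $\delta X$ give
$\prod|\lambda|^{-1}$, taken over the non-zero eigenvalues $\lambda$ of $i\cL$
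on $\cB_{\mathbb C}$.

It remains to find the Pfaffian, including its phase. To leading order we may
drop ${\cal M}_m$ and keep $\Delta$ only on the kernel. Introduce the complex
structure
\begin{equation}\label{idef}
\begin{aligned}
I&=\gamma_4^T\gamma_3=e_{12}-e_{34}+e_{58}+e_{67}\quad\hbox{on }\cB,\\
I&=\gamma_4\gamma_3^T=e_{01}-e_{23}+e_{47}+e_{56}\quad\hbox{on }\cF .
\end{aligned}
\end{equation}
It commutes with the $K_s$, and it commutes with $\Delta$ because $X_3=X_4=0$.
The Pfaffian of an antisymmetric matrix that commutes with $I$ is a constant
times its determinant on the eigenspace $\cB^+\oplus\cF^+$ where $I=i$. The
example $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ shows that
the constant is one. The eigenspace has dimension $qn$, a multiple of four, so
we may equally take the determinant of $i\cD$.

On the kernel this is the determinant of
$\left(\begin{smallmatrix}0&\Delta_0^\dagger\\-\Delta_0&0\end{smallmatrix}\right)$
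on $\cB_0^+\oplus\cF_0^+$. It is positive and equals the modulus of the real
determinant of $\Delta_0$, so it cancels (\ref{kernel}). The complement gives
$\prod_{\cB^+}\bar\lambda\,\prod_{\cF^+}\lambda$, while the remaining bosonic
factor is $\prod_{\cB^+}|\lambda|^{-2}$. The coefficient of $1/|G_\rho|$ in
(\ref{laplace}) therefore tends to
$\prod_{\cF^+}\lambda\big/\prod_{\cB^+}\lambda$, with zero eigenvalues omitted.

These eigenvalues can be read off from (\ref{kdef}) and (\ref{idef}). A
multiplet $(j,j')$ contributes
\begin{equation}\label{telescope}
\prod_{k=-j}^{j}\;\prod_{k'=-j'}^{j'}\frac{z^2}{(z+E_1)^2}\cdot
\frac{(z+E_1+iE_2)(z+E_1-iE_2)}{(z+iE_2)(z-iE_2)},\qquad z=E_1k+iE_2k',
\end{equation}
where each vanishing linear factor is replaced by one. For $d=6$ only the first
fraction is present, $j'=0$, and the product is $j^2/(j+1)^2$. This proves
(\ref{z46}) for $Z_6$. For $d=10$ the factor is $g(z)/g(z+E_1)$ with
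$g(z)=z^2/(z^2+E_2^2)$, so the product over $k$ telescopes. The product over
$k'$ also telescopes,
\begin{equation}
\prod_{k'=-j'}^{j'}g(v+iE_2k')=\frac{v^2+E_2^2j'^2}{v^2+E_2^2(j'+1)^2}.
\end{equation}
Dividing the value at $v=-E_1j$ by the value at $v=E_1(j+1)$ proves (\ref{z10}).

The model with $d=4$ has too few fermions for this deformation, so we connect it
to the one with $d=6$. In the latter, set $E_s=0$ and use $\zeta_1=0$,
$\zeta_2=MX_3$ and $\zeta_3=-MX_4$ in (\ref{wdef}). The cubic terms cancel,
leaving
\begin{equation}
V=V_0+\tfrac12M^2(|X_3|^2+|X_4|^2),
\end{equation}
and the fermions acquire the bilinear $-iM(\chi_2,\Psi_3)+iM(\chi_3,\Psi_4)$.
The left side of (\ref{bound}) with $\tau=3/2$ is bounded uniformly in $M$. For
$M\le1$ this follows, as in (\ref{uniform}), from
\begin{equation}
\cI_{3/2}\le C\int d^2y\,d^4z\;\br y^{-2}\br x^{-9/2}<\infty .
\end{equation}
For $M\ge1$ we repeat the proof of (\ref{bound}), defining $e$ and $\ell_\alpha$
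from the four massless matrices alone. The root components of $X_3$ and $X_4$
are $\lesssim1/(M+\ell_\alpha)$ and their Cartan components are $\lesssim1/M$.
Give the four massive fermions the scales $(M+\ell_\alpha)^{1/2}$ and $M^{1/2}$,
respectively. The entries of the fermion matrix are still bounded by products of
scales, and the new factors in the volume and in the Pfaffian cancel. What
remains is the massless bound for $d=4$, which is finite for $\tau<2$.

The integrand now decays only as a power, so we must examine the boundary term.
Insert a smooth cutoff $\varphi(|A|/R)$. The $M$ derivative of the integral is
then given by the insertion of $(Q\varphi)\,\partial_MW$. This is bilinear in
the fermions, with coefficients $\lesssim1/(RM)$. Two inserted fermions divide
the bound on the Pfaffian by their scales. One of them is $\chi_2$ or $\chi_3$,
whose scale is at least $\min(1,M)^{1/2}$, and the other has scale
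$\gtrsim\br A^{-3/2}$. The bound with $\tau=3/2$ shows that the derivative is
$O(1/R)$, locally uniformly in $M>0$. The full integral is therefore independent
of $M$.

The same bound justifies both limits in $M$. As $M\to0$ we obtain $Z_6$. As
$M\to\infty$ we use the variables $MX_3$ and $MX_4$, which are $\lesssim1$ in the
estimate. The massive fermions give $M^{2n}$, which cancels the jacobian. The
gaussian integral gives $(2\pi)^n$, and what is left is exactly $Z_4$. This
completes the proof of (\ref{z46}).

We now specialize to D-instantons. By Schur's lemma a centralizer in $SU(N)/Z_N$
is finite only when $\rho$ is irreducible on ${\mathbb C}^N$, and it is then
trivial. In (\ref{z46}) the spins are $1,\dots,N-1$, so $Z_4(N)=Z_6(N)=1/N^2$. In
(\ref{z10}) there is one term for each factorization $N=ab$, with integer spins
$0\le j<a$ and $0\le j'<b$, omitting $(0,0)$. The product telescopes once more
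and gives
\begin{equation}\label{divisor}
Z_{10}(N)=\sum_{ab=N}\frac{a^2+tb^2}{(1+t)a^2b^2}=\sum_{a|N}\frac1{a^2},
\end{equation}
as conjectured in \cite{gg2}. The parameter $t$ drops out, as it must.

For other groups it is convenient to let $t\to0$. The factor in (\ref{z10})
tends to $1$ if $j>0$ and to $j'^2/(j'+1)^2$ if $j=0$. The multiplets with $j=0$
span the centralizer of the first $su(2)$. Summing over the second $su(2)$ by
means of (\ref{z46}) then gives
\begin{equation}\label{reduction}
Z_{10}(G)=\sum_{\rho:\,su(2)\to\g}Z_4(G_\rho).
\end{equation}
This sum runs over all classes for which $G_\rho$ has a semisimple Lie algebra
or is finite, and a finite group counts $1/|G_\rho|$. It is the relation
suggested by the mass deformation arguments of \cite{vw,mns,kac}. The global
form of $G_\rho$ matters through its volume, so that $Z_4(SU(2))=1/8$.

For example, $G_2$ has two classes with finite centralizers, of orders $1$ and
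$6$, and their spins are $\{1,5\}$ and $\{1,1,1,2\}$. The other three classes
have centralizers $SU(2)$, $SU(2)$ and $G_2$. Hence
\begin{equation}
Z_4(G_2)=\frac{25}{144}+\frac1{6\cdot144}=\frac{151}{864},\qquad
Z_{10}(G_2)=1+\frac16+\frac28+\frac{151}{864}=\frac{1375}{864}.
\end{equation}
Both agree with the residue calculations in \cite{staudacher}.

We turn to the measure for two clusters. Take $(A,A)=-2\tr A^2$ for
antihermitian $A$, and let
\begin{equation}
h=\frac iN\,{\rm diag}\,(N_2\,{\bf 1}_{N_1},\,-N_1\,{\bf 1}_{N_2}),\qquad
|h|^2=\frac{2N_1N_2}N .
\end{equation}
Then $\g={\mathbb R}h\oplus\g'\oplus\mathfrak m$, where
$\g'=su(N_1)\oplus su(N_2)$. The off-diagonal part $\mathfrak m$ has dimension
$2\nu$, with $\nu=N_1N_2$, and $\ad h$ is a complex structure on it. The gauge
transforms of $A_\mu=x_\mu h$ form a cone. For a small fixed $\delta$, a tubular
neighbourhood of this cone consists of the gauge transforms of
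\begin{equation}\label{tube}
A_\mu=x_\mu h+Y_\mu+\omega_\mu,\qquad x\cdot\omega=0,\qquad
|Y|^2+|\omega|^2<\delta^2|x|^2,
\end{equation}
with $Y_\mu\in\g'$ and $\omega_\mu\in\mathfrak m$. Let $\theta h$ be the
component of the fermions along $h$. We define ${\cal Z}_{N_1N_2}(x,\theta)$ by
performing all the integrations in (\ref{zdef}) over this region except those
over $x$ and $\theta$. The region contributes
$\int d^dx\,d^{2q}\theta\,{\cal Z}_{N_1N_2}$ to $Z_d(N)$, or half of this when
$N_1=N_2$, since $x$ and $-x$ are then gauge equivalent.

The limit $L\to\infty$ can be taken under the integral. When $V_0\le\Lambda^4$,
the commutators with the matrix along $x$ give $|\omega|\lesssim1/L$, and hence
$V_0(Y)\lesssim1$. Apply the proof of (\ref{bound}) to $Y$. Assign the scale
$L^{1/2}$ to the fermions in $\mathfrak m$ and $L^{-3/2}$ to $\theta$. The scales
in $\g'$ are $\gtrsim L^{-3/2}$, because $|Y|<\delta L$. The entries involving
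$\omega$ are $\lesssim1/L$, so all entries are again bounded by products of
scales. The jacobian for the gauge condition in (\ref{tube}) is homogeneous of
degree $2\nu$, is $O(L^{2\nu})$, and equals $L^{2\nu}$ at $Y=\omega=0$. Changing
variables to $\hat\omega=L\omega$ gives $L^{-2\nu(d-1)}$, and the fermions in
$\mathfrak m$ give $L^{2\nu q}$. These three powers cancel. Every coefficient in
the expansion in $\theta/L^{3/2}$ is therefore dominated by an integrable
function of $Y$ and $\hat\omega$ that does not depend on $L$.

At fixed $Y$ and $\hat\omega$ the bosonic action tends to
$V_0(Y)+\frac12|\hat\omega|^2$. The fermions $\eta\in\mathfrak m$ decouple from
$\g'$, and their surviving terms in the exponent are
\begin{equation}
\tfrac12L\,(\eta,[h,\eta])-i\,(\eta,[h,\omega_j])\,\hat\Gamma^j\theta .
\end{equation}
Completing the square leaves $\frac12S_{jk}(\hat\omega_j,[h,\hat\omega_k])$, and
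the gaussian average over $\hat\omega$ is
\begin{equation}\label{average}
{\mathbb E}\,\exp\left(\tfrac12S_{jk}(\hat\omega_j,[h,\hat\omega_k])\right)
=\det(1+S^2)^{-\nu/2}.
\end{equation}
The integrals over $\g'$ are those of the two separate clusters. The stabilizer
of $h$ has volume $2\pi|h|$ times the volumes of $SU(N_1)/Z_{N_1}$ and
$SU(N_2)/Z_{N_2}$, and the measures for $x$ and $\theta$ carry a factor
$|h|^{d-2q}$. Together with the normalization in (\ref{zdef}) this leaves
$(2\pi)^{-(d+1)/2}|h|^{3-d}Z_d(N_1)Z_d(N_2)$, which proves (\ref{cluster}).

The determinant in (\ref{cluster}) is the one-loop interaction of \cite{aikkt},
taken once for each pair of instantons in different clusters. The derivation
shows that it is unaffected by the strong coupling inside the clusters, which
enters only through the weights (\ref{divisor}). At $\theta=0$ the measure tends
to a constant, so the potential flattens out at large distance for all charges.
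In ten dimensions the Fierz identity $\tr S^2=0$ holds \cite{aikkt}, and the
first fermionic term is of order $\theta^8/L^{12}$. These are the two
long-distance behaviours found for $N=2$ in \cite{gg1}.

The term in which all of $\theta$ is integrated out has a positive coefficient.
Regard polynomials in $\theta$ as forms on ${\mathbb R}^{2q}$, and let $\Phi_k$ be
the part of degree $k$ in $\det(1+S^2)^{-1/2}$. It vanishes unless $k$ is a
multiple of four, and $\Phi_4=0$ when $d=10$. The top component of
(\ref{average}) is therefore
\begin{equation}\label{top}
\nu\,\Phi_{2q}+\tfrac12\nu(\nu-1)\,\Phi_q\wedge\Phi_q .
\end{equation}
For $\nu=1$ the matrix $(\hat\omega_j,[h,\hat\omega_k])$ has rank two. The
exponent in (\ref{average}) is then a positive multiple of
$\Omega=\theta\,(e\cdot\hat\Gamma)(e'\cdot\hat\Gamma)\,\theta$ for some
orthonormal $e$ and $e'$. This is proportional to the K\"ahler form of an
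orthogonal complex structure. All these structures are continuously connected to
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so $\Omega^q$ is
positive and $\Omega^{q/2}$ is self-dual. Averaging shows that $\Phi_{2q}>0$ and
that $\Phi_q$ is self-dual, so (\ref{top}) is positive. By rotational
invariance, in every direction of $x$,
\begin{equation}
\int d^{2q}\theta\;{\cal Z}_{N_1N_2}\sim\frac{c_{N_1N_2}}{L^{3(d-2)}},\qquad
c_{N_1N_2}>0 .
\end{equation}

Configurations with more than two clusters are negligible in comparison. In the
proof of (\ref{bound}), $h_r$ is orthogonal to $r-1$ independent roots, so it is
conjugate to a multiple of one of the matrices $h$. The distance from $A$ to the
corresponding cone is thus $\lesssim\ell_{r-1}$, where $\ell_0=1$. Outside all
the regions (\ref{tube}) we must then have $\ell_r\ge\ell_{r-1}\gtrsim|A|$. By
(\ref{pfbound}), the part of this set with $|A|>R$ has absolute weight
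$O(R^{-2(2d-6)})$.

Let $\varphi(A)$ be bounded and gauge invariant, vanishing near $A=0$, and
continuous at almost every point of the cones. The dominated convergence
argument above applies with $\varphi(A/R)$ inserted in (\ref{zdef}). The
normalized expectation value therefore obeys
\begin{equation}\label{tail}
\lim_{R\to\infty}R^{2d-6}\;{\mathbb E}\,\varphi(A/R)=\frac1{2Z_d(N)}
\sum_{N_1=1}^{N-1}c_{N_1N_2}\int\frac{d^dx}{|x|^{3(d-2)}}\;\varphi(xh).
\end{equation}
In particular, the mean number of eigenvalues of one hermitian matrix that
exceed $R$ is asymptotic to a positive constant times $R^{-(2d-6)}$, for every
$N\ge2$. This is the integrated form of the density $\lambda^{-(2d-5)}$
conjectured by Krauth and Staudacher \cite{ks}. It also follows that the moment
of $|A|^\tau$ diverges for $\tau\ge2d-6$. The range of convergence found in
\cite{aw} is thus sharp for $SU(N)$, a point recorded as unproved in
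\cite{martina}.

Two limitations remain. The formula (\ref{cluster}) is asymptotic, and we have
not found a closed form at finite separation for $N>2$ like the parabolic
cylinder function of \cite{gg1}. The results also concern the matrix integral
alone. They do not determine the boundary term that relates it to the Witten
index of the D-particle quantum mechanics.

\begin{thebibliography}{99}
\bibitem{witten} E. Witten, {\it Bound states of strings and $p$-branes},
hep-th/9510135.
\bibitem{ikkt} N. Ishibashi, H. Kawai, Y. Kitazawa and A. Tsuchiya, {\it A
large-$N$ reduced model as superstring}, hep-th/9612115.
\bibitem{gg1} M.B. Green and M. Gutperle, {\it Configurations of two
D-instantons}, hep-th/9612127.
\bibitem{yi} P. Yi, {\it Witten index and threshold bound states of D-branes},
hep-th/9704098.
\bibitem{ss} S. Sethi and M. Stern, {\it D-brane bound states redux},
hep-th/9705046.
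\bibitem{gg2} M.B. Green and M. Gutperle, {\it D-particle bound states and the
D-instanton measure}, hep-th/9711107.
\bibitem{mns} G. Moore, N. Nekrasov and S. Shatashvili, {\it D-particle bound
states and generalized instantons}, hep-th/9803265.
\bibitem{kns} W. Krauth, H. Nicolai and M. Staudacher, {\it Monte Carlo approach
to M-theory}, hep-th/9803117.
\bibitem{staudacher} M. Staudacher, {\it Bulk Witten indices and the number of
normalizable ground states in supersymmetric quantum mechanics of orthogonal,
symplectic and exceptional groups}, hep-th/0006234.
\bibitem{fischbacher} T. Fischbacher, {\it Bulk Witten indices from $D=10$ Yang
Mills integrals}, hep-th/0312262.
\bibitem{pestun} V. Pestun, {\it ${\cal N}=4$ super Yang--Mills matrix integrals
for almost all simple gauge groups}, hep-th/0206069.
\bibitem{eager} R. Eager, {\it Supersymmetric Yang--Mills matrix integrals
revisited}, arXiv:1909.13798.
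\bibitem{aw} P. Austing and J.F. Wheater, {\it Convergent Yang--Mills matrix
theories}, hep-th/0103159.
\bibitem{hl} S.A. Hartnoll and J. Liu, {\it The polarised IKKT matrix model},
arXiv:2409.18706.
\bibitem{kmpvz} S. Komatsu, A. Martina, J. Penedones, A. Vuignier and X. Zhao,
{\it Einstein gravity from a matrix integral -- Part II}, arXiv:2411.18678.
\bibitem{martina} A. Martina, {\it Massive deformations of supersymmetric
Yang--Mills matrix models}, arXiv:2507.17813.
\bibitem{austing} P. Austing, {\it Yang--Mills matrix theory}, hep-th/0108128.
\bibitem{cdfn} E. Corrigan, C. Devchand, D.B. Fairlie and J. Nuyts, {\it
First-order equations for gauge fields in spaces of dimension greater than
four}, Nucl. Phys. B214 (1983) 452.
\bibitem{aikkt} H. Aoki, S. Iso, H. Kawai, Y. Kitazawa and T. Tada, {\it
Space-time structures from IIB matrix model}, hep-th/9802085.
\bibitem{aw2} P. Austing and J.F. Wheater, {\it Adding a Myers term to the IIB
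matrix model}, hep-th/0310170.
\bibitem{vw} C. Vafa and E. Witten, {\it A strong coupling test of S-duality},
hep-th/9408074.
\bibitem{kac} V.G. Kac and A.V. Smilga, {\it Normalized vacuum states in
${\cal N}=4$ supersymmetric Yang--Mills quantum mechanics with any gauge group},
hep-th/9908096.
\bibitem{ks} W. Krauth and M. Staudacher, {\it Eigenvalue distributions in
Yang--Mills integrals}, hep-th/9902113.
\end{thebibliography}

\end{document}
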